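# A common cause of sine kernel statistics: driven particles, quantum gases and dependent random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a condition under which particles on the line with repulsion exponent $\beta>0$ have the local statistics of the $\mathrm{Sine}_\beta$ process, and we verify it in three settings. Diffusing particles with inverse-distance repulsion acquire these statistics after any time $t\gg 1/N$, from arbitrary initial data, under additional forces that need not be conservative, reciprocal or Markovian. All low-energy states of a quantum gas with inverse-square and mean-field interactions have them. A random Hermitian matrix has them whenever the Hessian of its density has integrated trace norm $o(N^3\log N)$, whatever the dependence between the entries, and this threshold is sharp. The last result covers log-concave matrices with bounded Fisher information and uniform distributions on convex bodies comparable to a ball.

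## 1. Introduction and main results

Sine kernel statistics are observed in systems with no visible connection to matrices, such as buses [23] and parked cars [1]. Götze and Venker [20] proposed that only the order $\beta$ of the repulsion at short distances matters. They proved this for $\beta=2$, an analytic pair interaction and a sufficiently convex external field, and noted that a common cause for the many occurrences of the sine kernel had not been found. Their systems are Gibbs measures with an explicit pair potential. Traffic, however, is not in thermal equilibrium, and neither a quantum ground state nor the spectrum of a general random matrix has this form. In this article we isolate a property that all of these share and that forces universality.

Fix $\beta>0$ and consider probability densities
$$P_N(x)=|\Delta(x)|^\beta F_N(x),\qquad \Delta(x)=\prod_{i<j}(x_j-x_i),\tag{1}$$
where $F_N\ge0$ is symmetric and $C^1$. We order the particles increasingly and write $g_i=x_{i+1}-x_i$ and $\mu_N=N^{-1}\sum_i\delta_{x_i}$. Given a probability density $\rho$, put
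$$\Xi_{N,E}=\sum_j\delta_{N\rho(E)(x_j-E)}.$$
The Gaussian ensemble has $F_N\propto e^{-\beta N|x|^2/4}$. Valkó and Virág [29] proved that for this ensemble, with $\rho$ the semicircle density and $|E|<2$, the process $\Xi_{N,E}$ converges in law to a stationary process of intensity one, called $\mathrm{Sine}_\beta$. For $\beta=2$ it is determinantal with the sine kernel. Let $\mathsf Q_\beta$ be the law of its gap sequence under the Palm measure.

We use two notions of bulk universality.

**(S)** For every $m$ and every bounded continuous $\Psi$ on $(0,\infty)^m$ that is invariant under dilations,
$$\frac1N\sum_i\Psi(g_i,\dots,g_{i+m-1})\to\mathsf Q_\beta(\Psi)\quad\text{in probability}.$$

**(F)** For every $\Phi(\Xi)=\exp(-\int\varphi\,d\Xi)$ with $0\le\varphi\in C_c(\mathbb R)$,
$$\int\rho(E)\,\big|\mathbb E\,\Phi(\Xi_{N,E})-\mathrm{Sine}_\beta(\Phi)\big|\,dE\to0 .$$

Property (S) describes the spacings after unfolding by the local mean spacing. Property (F) is universality at fixed energies outside a set of vanishing $\rho$-measure.

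Universality is known for $\beta$-ensembles [5], for Wigner matrices [15], and for the systems of [20] with general $\beta$ [30]. Recently $\mathrm{Sine}_\beta$ has been characterized by its free energy [13], its DLR equations [3, 8] and, for rational $\beta$, its loop equations [6]. Applications of these characterizations require a priori information such as a local law. Our condition requires none.

Let $b_i=\partial_i\log F_N$ be the force on $x_i$ that is not due to the repulsion. For a block $B=\{p+1,\dots,p+K\}$ with $1\le p<N-K$, put
$$L_B=x_{p+K+1}-x_p,\qquad \operatorname{osc}_Bb=\max_{i,j\in B}|b_i-b_j|,\qquad \mathcal F_B=\sigma(x_l:l\notin B).$$
The condition says that neighbours feel almost the same force.

**(L)** For each fixed $K$, $\ \displaystyle\frac1N\sum_p\mathbb E\min\{1,\mathbb E[L_B\operatorname{osc}_Bb\mid\mathcal F_B]\}\to0$.

Let $\theta_\eta(t)=\eta/(\pi(t^2+\eta^2))$ and $\rho_\eta=\theta_\eta*\mu_N$. We also refer to tightness and to the local law:

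**(T)** The measures $\mathbb E\mu_N$ are tight.

**(LL)** $\mathbb E\|\rho_{\eta}-\rho\|_{L^1}\to0$ whenever $\eta=\eta_N\to0$ and $N\eta\to\infty$.

**Theorem 1.1.** *For every $\beta>0$, (L) implies (S), and (L) together with (LL) implies (F).*

The first application is to systems out of equilibrium. Write $G_i(x)=\sum_{j\ne i}(x_i-x_j)^{-1}$. Let $x(s)$ be a continuous ordered solution of
$$dx_i=\Big(\frac1NG_i(x)+a_i(s)\Big)ds+\sqrt{\frac2{\beta N}}\,dW_i .\tag{2}$$
Here $W$ is a Brownian motion in some filtration and the $a_i$ are arbitrary progressively measurable processes. The $a_i$ and all $(x_i-x_j)^{-1}$ are assumed integrable in time almost surely.

**Theorem 1.2.** *Let $\beta>0$ and $Nt_N\to\infty$. Suppose that*
$$\sup_{s\le t_N}\mathbb E\frac1N\sum_i|x_i(s)|=O(1),\qquad V_N:=\sup_{s\le t_N}\mathbb E\sum_i|a_{i+1}(s)-a_i(s)|=o(\sqrt N).$$
*Then $x(t_N)$ satisfies (S). The bound $V_N=o(N)$ suffices if $(Ng_i(t_N))^{-1}$ is tight for a uniformly chosen $i$.*

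**Remark.** (a) The theorem covers $a_i=A_s(x_i)$ for any adapted random function $A_s$ with uniformly bounded variation. Examples are non-reciprocal interactions, feedback controls and forces with memory. It applies to steady states without detailed balance.

(b) For $a=0$, relaxation on the time scale $1/N$ is Dyson's conjecture [12]. The results of [21, 24] concern $\beta\ge1$, regular initial data, times at least $N^{-1+\varepsilon}$, and at most a smooth external potential. See [9] for $\beta=2$.

The second application is to quantum gases. For a probability measure $\mu$ let $\mathcal W(\mu)=\int V\,d\mu+\mathcal W_0(\mu)$. Here $V\ge0$ is continuous and tends to infinity at most polynomially, and $\mathcal W_0$ is bounded and weakly continuous. Consider
$$-\sum_i\partial_i^2+\beta\Big(\frac\beta2-1\Big)\sum_{i<j}(x_i-x_j)^{-2}+N^3\mathcal W(\mu_N).$$
We define this operator by closing the form
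$$\mathcal H_N(\psi)=\int|\nabla\phi|^2|\Delta|^\beta+N^3\int\mathcal W(\mu_N)|\psi|^2,\qquad \psi=|\Delta|^{\beta/2}\phi,$$
on symmetric $\phi\in C_c^\infty$. For $\beta=2$ it describes interacting spinless fermions.

**Theorem 1.3.** *Let $\beta>0$, and let $\psi_N$ be normalized states whose energy exceeds the ground state energy by $o(N^3)$. Then $|\psi_N|^2$ satisfies (S). If*
$$e(\rho)=\frac{\beta^2\pi^2}{12}\int\rho^3+\mathcal W(\rho)$$
*has a unique minimizer among probability densities, then (LL) and (F) hold for that minimizer.*

**Remark.** The harmonic trap is exactly solvable [27]. See [10] for non-interacting fermions and [17] for the macroscopic limit of interacting ones.

The third application is to random matrices. Let $H$ be an $N\times N$ real symmetric, complex Hermitian or quaternion self-dual matrix, so that $\beta=1,2,4$ respectively. Suppose $H$ has a density $f$, and use the scalar product $\operatorname{Re}\operatorname{Tr}AB$ on matrices. Put
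$$\mathcal R(f)=N^{-3}\int\|\nabla^2f\|_1,\qquad \mathcal I(f)=N^{-3}\int\frac{|\nabla f|^2}{f},$$
where $\|\cdot\|_1$ is the trace norm of the Hessian. For nonsmooth $f$, take the increasing limits over Gaussian convolutions of $f$. Both quantities are of order one for the Gaussian ensembles.

**Theorem 1.4.** *Let $x$ be the spectrum of a matrix with density $f_N$.*

*(a) If (T) holds and $\mathcal R(f_N)=o(\log N)$, then (S) holds.*

*(b) If $\mathcal R(f_N)=O(1)$ and $\mu_N$ converges weakly in probability to a deterministic probability measure, then this measure has a density $\rho$, and (LL) and (F) hold.*

*(c) There are densities satisfying (T), $\mathcal I(f_N)=O(1)$ and $\mathcal R(f_N)=O(\log N)$ for which (S) fails.*

**Corollary 1.5.** *Under (T), the spectrum of $H$ satisfies (S) in each of the following cases.*

*(a) The density $f$ is log-concave and $\mathcal I(f)=o(\log N)$.*

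*(b) $H$ is uniform on a convex body containing the Hilbert–Schmidt ball of radius $r_N\sqrt N$ about $0$, where $r_N^2\log N\to\infty$.*

*(c) $H$ is the sum of two independent matrices with $\mathcal I=o(\log N)$.*

*(d) $f=e^{-NU}$ with $U\in C^2$ and $\mathbb E\|\nabla^2U\|_1=o(N^2\log N)$.*

**Remark.** (a) Published results for dependent, non-invariant matrices assume decay of correlations [2, 14] or weak coupling [16]. Theorem 1.4 assumes no structure of this kind.

(b) The works cited above reach every bulk location, often with rates. Our theorems allow exceptional locations and do not assert convergence of correlation functions.

(c) We do not know whether every isotropic log-concave matrix satisfies (S).

The proof compares a block of particles with its own equilibrium configuration. An integration by parts bounds the energy of the difference, and the limiting gap process is identified by a monotone coupling. Conditioning on blocks comes from [5], and couplings of this kind go back to [19]. The uniqueness statement of Section 4 is close to those of [3, 8, 13]; we prove it in the form that we need. The shift argument of Section 5 is that of Fröhlich and Pfister [18], used for log-gases in [4, 8]. For matrices, the key observation is that $\mathcal R$ is convex in $f$, so it decreases when $f$ is averaged over conjugations, and that it controls differences of forces at all $\log N$ scales simultaneously.

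The paper is organized as follows. Section 2 gives sufficient conditions for (L) and a first example. Sections 3–5 prove Theorem 1.1, and Section 6 proves the remaining results. Two deterministic lemmas are in the Appendix.

## 2. A first example

Put
$$D_N=N^{-3}\,\mathbb E\sum_{i<j}\frac{|b_i-b_j|}{x_j-x_i}.$$

**Lemma 2.1.** *Under (T), each of the following implies (L):*

*(a) $\sum_{\varepsilon N\le i\le(1-\varepsilon)N}\mathbb E|b_{i+1}-b_i|=o(N^2)$ for every $\varepsilon>0$;*

*(b) $D_N=o(\log N)$.*

*Proof.* Fix $K$ and choose $p$ uniformly. The symbols $O_P$ and $o_P$ refer to the joint law of $(x,p)$. Call $p$ inner if $x_p,\dots,x_{p+\lfloor\sqrt N\rfloor}$ exist and lie in $[-R,R]$. By (T), this has probability close to one for large $R$. Telescoping gives
$$\sum_{p\text{ inner}}(x_{p+d}-x_p)\le2Rd,\qquad d\le\sqrt N.\tag{3}$$
Hence $L_B=O_P(1/N)$. Under (a) we have $\mathbb E[\operatorname{osc}_Bb\mid\mathcal F_B]=o_P(N)$. Since $L_B$ is $\mathcal F_B$-measurable, (L) follows.

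For (b), consider the $\mathcal F_B$-measurable quantities
$$S_B=\sum_{j>p+K}(x_j-x_p)^{-1},\qquad \Lambda=\sum_{K<d\le\sqrt N}\frac1d\sim\tfrac12\log N.$$
By Cauchy–Schwarz, $\Lambda^2\le S_B\sum_{K<d\le\sqrt N}(x_{p+d}-x_p)/d^2$. So (3) gives $\sum_{p\text{ inner}}S_B^{-1}\le2R/\Lambda$, and therefore $S_B^{-1}=O_P(1/(N\log N))$.

For $i,i'\in B$ and $j>p+K$, use $|b_i-b_{i'}|\le|b_i-b_j|+|b_{i'}-b_j|$ to obtain
$$S_B\operatorname{osc}_Bb\le2\sum_{i\in B}\sum_{j>i}\frac{|b_i-b_j|}{x_j-x_i}.$$
Thus $\mathbb E[S_B\operatorname{osc}_Bb\mid\mathcal F_B]=o_P(N^2\log N)$. Multiplying by $L_B/S_B$ proves (L). ∎

As an illustration, take the weights of [20],
$$F_N\propto\exp\Big(-N\sum_iQ(x_i)-\sum_{i<j}h(x_i-x_j)\Big),$$
with $Q\in C^1$, $h$ even and $h'$ uniformly continuous, and assume (T). For inner $p$ we have $\operatorname{osc}_Bb\le N\omega(L_B)$, where $\omega$ is a modulus of continuity. Since $L_B=O_P(1/N)$, condition (L) holds. In particular it holds for the Gaussian ensemble, which also has $D_N\le\beta/4$.

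## 3. The associated equilibrium configuration

Assume (L) in Sections 3 and 4. Choose $K=K_N\to\infty$ so slowly that $K=o(N)$ and the average in (L) is at most $K^{-2}$. Call a block *good* if $\mathbb E[L_B\operatorname{osc}_Bb\mid\mathcal F_B]\le1/K$. Fix a residue class of $p$ modulo $K$ for which the sum in (L) is smallest. Its blocks are disjoint, and the good ones cover all but $o(N)$ indices in expectation.

A *fibre* of $B$ is a set of ordered configurations with prescribed $(x_l)_{l\notin B}$ and prescribed $\sum_{i\in B}x_i$. It is a bounded convex polytope of dimension $K-1$. The strictly concave function $\log\Delta$ has a unique maximizer $z$ on it, and $G_i(z)$ is the same for all $i\in B$.

Put $\chi(r)=(r-1)^2/r$, and for $i\in B$ define
$$\gamma_i=z_{i+1}-z_i,\qquad \mathcal E_i=\sum_{j\ne i}\chi\Big(\frac{x_j-x_i}{z_j-z_i}\Big).$$
For the $o(N)$ indices in no block, set $\gamma_i=1/N$.

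**Lemma 3.1.** *On the event that $B$ is good, $\mathbb E[\sum_{i\in B}\mathcal E_i\mid\mathcal F_B]\le2(K+1)/\beta$.*

*Proof.* On each fibre, $P_N$ vanishes at the boundary and has an integrable gradient. Integrate by parts against $u=x-z$, whose divergence is $K-1$. This shows that
$$K-1+\sum_{i\in B}u_i(\beta G_i(x)+b_i)$$
has conditional mean zero. Since $\sum u_i=0$, we have $\sum u_iG_i(z)=0$ and $|\sum u_ib_i|\le KL_B\operatorname{osc}_Bb$. Finally,
$$\sum_{i\in B}u_i\big(G_i(z)-G_i(x)\big)=\sum_{i<j}\chi\Big(\frac{x_j-x_i}{z_j-z_i}\Big)\ge\frac12\sum_{i\in B}\mathcal E_i.\qquad∎$$

Let $I$ be an independent uniform index, and define
$$y_j=\frac{x_{I+j}-x_I}{\gamma_I},\qquad r_j=y_{j+1}-y_j .$$
Gaps with indices out of range are set equal to one. For a fixed $m$, as large as needed, let $A$ be the event that $I-m,\dots,I+m$ lie in one good block. Then $\mathbb P(A)\to1$. Call $v\in\mathbb R^{\mathbb Z}$ *balanced* if it has finite support and $\sum v_j=0$.

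**Proposition 3.2.** *As $N\to\infty$:*

*(a) $\gamma_{I+j}/\gamma_I\to1$ in probability for each $j$;*

*(b) $\limsup\mathbb E[1_A\mathcal E_I]\le2/\beta$;*

*(c) $\lim_{M\to\infty}\limsup_N\mathbb P(\sum_{|j|>M}y_j^{-2}>\varepsilon)=0$ for each $\varepsilon>0$, the sum running over existing particles;*

*(d) $\mathbb E[1_A\gamma_I|\sum_jv_jb_{I+j}|]\to0$ for each balanced $v$.*

*Proof.* Part (a) follows from Lemma A.1, and (b) from Lemma 3.1. Since $1/r\le2+\chi(r)$,
$$\sum_{|j|>M}y_j^{-2}\le(2+\mathcal E_I)^2\,\gamma_I^2\sum_{|j|>M}(z_{I+j}-z_I)^{-2}.$$
By Lemma A.1 and (a), the factor after $(2+\mathcal E_I)^2$ is at most $4/M+o_P(1)$. This proves (c). For (d), use $\gamma_I\le L_B$ to bound the expectation by $\|v\|_1/K$. ∎

## 4. Uniqueness of the limiting gap process

For $r\in(0,\infty)^{\mathbb Z}$, define $y$ by $y_0=0$ and $y_{j+1}-y_j=r_j$. Let $\partial_v$ denote differentiation along $y\mapsto y+tv$. Put
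$$\Gamma_j=\sum_{l\ne j}\Big(\frac1{y_j-y_l}-\frac1{j-l}\Big).$$

**Definition 4.1.** A stationary law $Q$ on $(0,\infty)^{\mathbb Z}$ is *admissible* if $\sum_{d\ge1}\mathbb E\chi(y_d/d)<\infty$ and
$$\mathbb E\Big[\partial_v\Psi+\beta\Psi\sum_jv_j\Gamma_j\Big]=0\tag{4}$$
for every balanced $v$ and every bounded $C^1$ function $\Psi$ of finitely many gaps with bounded derivatives.

We have $|r^{\pm1}-1|\le\sqrt{\chi(r)}+\chi(r)$. The first requirement therefore provides a sequence $(\alpha_d)\in\ell^2$ such that
$$\mathbb E|y_d/d-1|\le\alpha_d,\qquad\mathbb E|d/y_d-1|\le\alpha_d.\tag{5}$$
In particular, the series $\Gamma_j$ converges in $L^1$, $\mathbb Er_0=1$ and $\mathbb Er_0^{-1}<\infty$. Moreover $y_d/d\to1$ almost surely.

**Proposition 4.2.** *The laws of $r$ are tight, and every limit point is admissible.*

*Proof.* Tightness and stationarity follow from Proposition 3.2(a),(b), since $I+1$ has asymptotically the same law as $I$. The first requirement follows from (b) by Fatou's lemma.

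Let $v$ be supported in $(-m,m)$, and first let $\Psi(r_{-m},\dots,r_{m-1})$ have compact support in $(0,\infty)^{2m}$. For $M>m$ define the event
$$Z=\Big\{\sum_{l>M}(y_l-y_m)^{-2}+\sum_{l<-M}(y_l-y_{-m})^{-2}\le\varepsilon\Big\}.$$
Moving each $x_{I+j}$ by $tv_j$ leaves $A$, $Z$ and $\gamma_I$ unchanged. Integration by parts in this direction and Proposition 3.2(d) give
$$\mathbb E\,1_{A\cap Z}\Big[\partial_v\Psi+\beta\Psi\sum_jv_j\sum_{l\ne j}(y_j-y_l)^{-1}\Big]\to0.$$
Because $\sum v_j=0$, the terms with $|l|>M$ contribute at most $C\varepsilon$ on $Z$. The remaining expression is bounded and continuous.

Pass to a joint subsequential limit of $r$ and $1_{A\cap Z}$. By Proposition 3.2(c), the limiting indicator has mean tending to one as $M\to\infty$. Also $\sum_{|l|\le M,\,l\ne j}(y_j-y_l)^{-1}\to\Gamma_j$ in $L^1$. Letting $M\to\infty$ and then $\varepsilon\to0$ proves (4) for such $\Psi$.

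For general $\Psi$, cut off each gap smoothly outside $[\varepsilon,1/\varepsilon]$. The resulting error is at most $C\varepsilon^{-1}Q(r_0\le2\varepsilon)+o(1)$. It tends to zero because $\mathbb Er_0^{-1}<\infty$. ∎

**Proposition 4.3.** *There is at most one admissible law, and it is ergodic.*

*Proof.* Let $Q,Q'$ be admissible, with a common sequence $\alpha_d$ in (5). Fix $k$, and let $Y$ be the projection of $(y_1,\dots,y_k)$ onto the hyperplane of vectors with sum zero. By (4), the distributional gradient of the law of $Y$ is a finite measure. Hence this law has a density $q\in W^{1,1}$, and
$$\partial_vq=\beta\,\mathbb E[v\cdot\Gamma\mid Y]\,q$$
for $v$ in the hyperplane. The same holds for $Y'$.

*The coupling.* Let $\mathsf h$ be the even convex function with $\mathsf h(0)=0$ and $\mathsf h'(t)=\max(-\sqrt k,\min(t,\sqrt k))$. Couple $Y$ and $Y'$ optimally for the cost $c(Y-Y')$, where
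$$c(u)=k^{-1}\sum_{i<j}\mathsf h(u_i-u_j).$$
Extend the coupling to the full sequences by conditional sampling.

Kantorovich duality [31, Theorem 5.10] gives functions $\psi,\psi'$ with $\psi(s)+\psi'(s')\le c(s-s')$, with equality almost surely at $(Y,Y')$. As infima of translates of $c$ plus constants, they are Lipschitz and semiconcave. By Alexandrov's theorem they are almost surely twice differentiable at $Y$ and $Y'$. With $u=Y-Y'$ we get
$$\nabla\psi(Y)=-\nabla\psi'(Y')=w,\qquad w_i=\frac1k\sum_j\mathsf h'(u_i-u_j).$$
Shifting both arguments by the same vector shows that $\operatorname{Tr}\nabla^2\psi(Y)+\operatorname{Tr}\nabla^2\psi'(Y')\le0$.

The singular part of the Hessian of $\psi$ is nonpositive. Mollification and Fatou's lemma therefore give
$$\beta\,\mathbb E[w\cdot\Gamma]=\int\nabla q\cdot\nabla\psi\ge-\mathbb E\operatorname{Tr}\nabla^2\psi(Y).$$
Adding the corresponding inequality for $\psi'$ yields $\mathbb E[w\cdot(\Gamma-\Gamma')]\ge0$.

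*The estimate.* Separate the terms of $\Gamma_j$ with $l\notin\{1,\dots,k\}$. By (5) and $|w_i|\le\sqrt k$,
$$\mathbb E\sum_{i<j\le k}\frac{(w_i-w_j)(u_i-u_j)}{(y_i-y_j)(y_i'-y_j')}\le4\sqrt k\sum_{d\ge1}\frac{\min(d,k)}d\,\alpha_d=o(k),\tag{6}$$
where the last step uses $(\alpha_d)\in\ell^2$. Every term on the left is nonnegative, because $w_i$ is a nondecreasing function of $u_i$.

The term $(i,i+1)$ is at least $\chi(r_i/r_i')$ times the proportion of indices $l$ for which $|u_i-u_l|\le\sqrt k$ and $|u_{i+1}-u_l|\le\sqrt k$. By (5),
$$k^{-2}\sum_{i,l}\mathbb E|u_i-u_l|\le4\sum_{d\le k}\alpha_d=o(\sqrt k).$$
So for uniform $i$ this proportion tends to one in probability, and (6) gives $r_i/r_i'\to1$ in probability. The same holds simultaneously for any fixed number of consecutive indices. By stationarity, $Q=Q'$.

*Ergodicity.* Let $\mathcal A$ be an invariant event of positive probability. Approximate $1_{\mathcal A}$ by smooth $[0,1]$-valued functions of finitely many gaps. By invariance, we may shift these functions so that they do not depend on the gaps moved by $v$. Inserting them in (4) shows that $Q(\cdot\mid\mathcal A)$ is admissible, so it equals $Q$. ∎

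Thus $r$ converges in law to the unique admissible law $Q$, which depends only on $\beta$.

Let $\Psi$ be as in (S). Replace each summand in (S) by the average of $n$ consecutive summands, which changes the total by $O(n/N)$. The $L^1$-distance of the total from $Q(\Psi)$ is then asymptotically at most
$$\mathbb E_Q\Big|\frac1n\sum_{j<n}\Psi(r_j,\dots,r_{j+m-1})-Q(\Psi)\Big|.$$
This tends to zero as $n\to\infty$ by the ergodic theorem. We have proved (S) with $Q$ in place of $\mathsf Q_\beta$. The two laws are identified in the next section.

## 5. The local law and fixed energies

Put $\mathsf s(\zeta)=\int(t-\zeta)^{-1}d\mu_N(t)$, and write $\mathsf s(E+i\eta)=p(E)+i\pi\rho_\eta(E)$. Let $\xi=\theta_\eta*\psi$, where $\psi$ is a bounded function that may depend smoothly on the configuration. The Poisson integral formula gives
$$\frac1{N^2}\sum_{i,j}\frac{\xi(x_i)-\xi(x_j)}{x_i-x_j}=-\frac1\pi\int\psi\operatorname{Im}\mathsf s^2=-2\int\psi p\rho_\eta,$$
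where the diagonal terms are $\xi'(x_i)$. Integration by parts now yields a loop equation in the manner of [22]:
$$\mathbb E\sum_ib_i\xi(x_i)=\beta N^2\,\mathbb E\int\psi p\rho_\eta-\mathbb E\sum_i\Big[\Big(1-\frac\beta2\Big)\xi'(x_i)+(\theta_\eta*\partial_{x_i}\psi)(x_i)\Big].\tag{7}$$
In both uses of (7) all terms are integrable, so a cutoff at infinity can be removed.

**Proposition 5.1.** *Suppose that $D_N=O(1)$ and that $\mu_N\to\mu$ weakly in probability. Then $\mu$ has a density $\rho$, and (LL) holds.*

*Proof.* Let $\eta\to0$ with $N\eta\to\infty$, and put $\varepsilon=\max(\eta,1/(N\eta))$. In (7) take
$$\psi(E)=\int\kappa(E,E')\rho_\eta(E')\,dE',\qquad \kappa(E,E')=\frac{\tanh((p(E)-p(E'))/\varepsilon)}{|E-E'|+\varepsilon}.$$
Since $\kappa$ is antisymmetric and $t\tanh(t/\varepsilon)\ge|t|-\varepsilon$, we have $2\int\psi p\rho_\eta\ge J-1$, where
$$J=\iint\frac{|p(E)-p(E')|}{|E-E'|+\varepsilon}\,\rho_\eta(E)\rho_\eta(E')\,dE\,dE'.\tag{8}$$
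Next, $\xi(x_i)=N^{-1}\sum_j\tilde\kappa(x_i,x_j)$, where $\tilde\kappa=(\theta_\eta\otimes\theta_\eta)*\kappa$ is antisymmetric. Splitting the following integral at $|t|=|s-s'|/2$ and using $\eta\le\varepsilon$ gives
$$|\tilde\kappa(s,s')|\le\int\frac{\theta_{2\eta}(s-s'-t)}{|t|+\varepsilon}\,dt\le\frac5{|s-s'|}.$$
So the left side of (7) is at most $5N^2D_N$.

Finally, $|\xi'|\le C/(\varepsilon\eta)$ and $|\partial_{x_i}\psi|\le C/(N\varepsilon^2\eta^2)$. Since $N\varepsilon\eta\ge1$, we obtain $\mathbb EJ\le C(1+D_N)$. Apply Markov's inequality and Lemma A.2. ∎

Assume (L) for the rest of this section.

**Lemma 5.2.** *Let $\Psi(r)$ be bounded and $Q$-almost surely continuous. For each $\tau$, uniformly over measurable $w$ with $|w|\le1$,*
$$\mathbb E[w(x_I+\tau\gamma_I)\Psi(r)]-\mathbb E[w(x_I)]\,Q(\Psi)\to0.$$

*Proof.* By approximation, we may assume that $\Psi$ is continuous and depends only on $r_{-m},\dots,r_{m-1}$.

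*Step 1: a shift of small cost.* We find balanced vectors $v$ with $v_j=1$ for $|j|\le m$ such that
$$\Sigma=\sum_{j<l}\frac{(v_j-v_l)^2}{(y_j-y_l)^2}$$
is arbitrarily small in $Q$-probability.

Start from the logarithmic cutoff that equals one for $|j|\le M$ and zero for $|j|\ge M^2$. Subtract a distant, wide tent function of small height, so that the sum vanishes. Put $q_{jl}=|v_j-v_l|/|j-l|$ and $q_*=\max q_{jl}$. Then $\sum q_{jl}^2$ can be made arbitrarily small while the total variation of $v$ stays below $3$.

Let $X_d=d/y_d$. For $X_d>2$ we have $X_d\le4\chi(X_d)$. Also $\min(1,t^2)\le t\min(1,t)$ and $\sum_jq_{j,j+d}\le3$. Splitting according to whether $X_d\le2$ gives
$$\mathbb E_Q\min(1,\Sigma)\le4\sum q_{jl}^2+12\sum_d\mathbb E_Q[\chi(X_d)\min(1,q_*X_d)].$$
This is small by dominated convergence. For fixed $v$, Proposition 3.2(c) shows that the finite-$N$ version of $\Sigma$ converges in law to $\Sigma$. It also shows that $\gamma_I\sum v_jG_{I+j}$ is tight.

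*Step 2: invariance.* Let $\mathcal T_s$ move each $x_{I+j}$ by $s\gamma_Iv_j$, and extend $P_N$ by zero to unordered configurations. On $A$, this map is a translation within the affine span of a fibre. If $s^2\Sigma\le1/4$, then
$$\Delta(\mathcal T_sx)\Delta(\mathcal T_{-s}x)\ge(1-s^2\Sigma)\Delta(x)^2 .$$
If moreover $|\gamma_I\sum v_jG_{I+j}|\le C_1$, then $\Delta(x)\le C_2\Delta(\mathcal T_{s'}x)$ for all $|s'|\le|s|$. Call this event $Z$. The fundamental theorem of calculus and a change of variables give
$$\mathbb E\,1_{A\cap Z}\Big|\frac{F_N(\mathcal T_{\pm s}x)}{F_N(x)}-1\Big|\le C\,\mathbb E\Big[1_A\gamma_I\Big|\sum_jv_jb_{I+j}\Big|\Big]\to0.$$
Hence the integral of $\sqrt{P_N(\mathcal T_sx)P_N(\mathcal T_{-s}x)}$ over $A$, averaged over $I$, is asymptotically as close to one as we wish. This integral is the Hellinger affinity of $P_N$ and $P_N\circ\mathcal T_{2s}$. Taking $2s=\tau$, we obtain
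$$\mathbb E[w(x_I+\tau\gamma_I)\Psi]=\mathbb E[w(x_I)\Psi]+o(1).$$

*Step 3: averaging.* By Step 2 we may replace $w(x_I+\tau\gamma_I)$ by
$$\bar w_I=T^{-1}\int_0^Tw(x_I+s\gamma_I)\,ds.$$
For fixed $j$ we have $|\bar w_{I+j}-\bar w_I|\le2|y_j|/T+o_P(1)$. So $\Psi$ may be replaced by the average of its first $n$ shifts, at asymptotic cost $O(n/T)$. Let $T\to\infty$ and then $n\to\infty$, and use ergodicity. ∎

*Proof of Theorem 1.1.* Assume (LL), and put
$$n_T(E)=T^{-1}\#\{j:E<x_j\le E+T/N\}.$$
If $T\to\infty$ and $T=o(N)$, then $\mathbb E\|n_T-\rho\|_1\to0$. Indeed, convolving the box kernel with $\theta_{\sqrt T/N}$ changes it by $o(1)$ in $L^1$.

Let $\mathbf E$ be an independent point with density $\rho$, and put $i(E)=\#\{j:x_j\le E\}$. For any index set $\mathcal B$, the set $\{E:n_T(E)>0,\ i(E)\in\mathcal B\}$ has length at most $T|\mathcal B|/N$. Letting $T\to\infty$ slowly, we see that every property that holds with probability tending to one at the index $I$ also does so at $i(\mathbf E)$.

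Under $Q$ we have $y_d/d\to1$. So for slowly growing $T$, at the index $i(\mathbf E)$, we have $y_d/d\to1$ uniformly for $\sqrt T\le d\le T^2$, in probability. Take $d=Tn_T(\mathbf E)\sim T\rho(\mathbf E)$. Then
$$y_d-y_1\le \frac{T}{N\gamma_{i(\mathbf E)}}\le y_{d+1},$$
and therefore $N\gamma_{i(\mathbf E)}\rho(\mathbf E)\to1$ in probability.

Choose $A_N\to\infty$ so slowly that $\mathbb E[r_01_{r_0\le A_N}]\to\mathbb E_Qr_0=1$. Define
$$\hat\rho(E)=\frac{1\{g_{i(E)}\le A_N\gamma_{i(E)}\}}{N\gamma_{i(E)}}$$
between the extreme particles, and $\hat\rho=0$ elsewhere. Then $\mathbb E\int\hat\rho\to1$, and Scheffé's lemma gives
$$\mathbb E\|\hat\rho-\rho\|_1\to0.\tag{9}$$
Consequently, uniformly over $|w|\le1$,
$$\int w\rho\,\mathbb E\Phi(\Xi_{N,E})\,dE=\mathbb E\Big[1_{r_0\le A_N}\int_0^{r_0}w(x_I+t\gamma_I)\,\Phi\Big(\sum_j\delta_{y_j-t}\Big)dt\Big]+o(1).$$
The variables $r_01_{r_0\le A_N}$ are uniformly integrable. By Lemma 5.2, the right side equals $\mathbb E[w(x_I)]\,\mathsf S(\Phi)+o(1)$, where
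$$\mathsf S(\Phi)=\mathbb E_Q\int_0^{r_0}\Phi\Big(\sum_j\delta_{y_j-t}\Big)dt .$$
Thus $\mathsf S$ is the stationary process whose Palm gap law is $Q$. Taking $\Phi=1$ shows that $\mathbb Ew(x_I)=\int w\rho+o(1)$. Taking $w$ to be the sign of $\mathbb E\Phi(\Xi_{N,E})-\mathsf S(\Phi)$ proves (F) with $\mathsf S$ in place of $\mathrm{Sine}_\beta$.

The Gaussian ensemble satisfies (L). It satisfies (LL) by the semicircle law and Proposition 5.1. The theorem of Valkó and Virág now gives $\mathsf S=\mathrm{Sine}_\beta$, and hence $Q=\mathsf Q_\beta$. ∎

Note that (9) also shows that $(Ng_I)^{-1}$ is tight for the Gaussian ensemble.

## 6. Proofs of Theorems 1.2, 1.3 and 1.4

*Proof of Theorem 1.2.* We use the following facts about (2) with $a=0$. For every $\beta>0$ and every ordered initial point $x^0$, there is a unique strong solution [7]. It is a radial Dunkl process [11]. By [25, 26], its law at time $\delta$ has the form (1) with
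$$F_N(x)=c\,e^{-\beta N(|x|^2+|x^0|^2)/(4\delta)}\int e^{\beta N\langle x,\zeta\rangle/(2\delta)}\,d\nu_{x^0}(\zeta).\tag{10}$$
Here $\nu_{x^0}$ is a symmetric probability measure on the convex hull of the permutations of $x^0$.

Choose $\delta\le\min(1,t_N)$ with $N\delta\to\infty$ and $\sqrt\delta\,V_N\to0$. On $[t_N-\delta,t_N]$, let $\tilde x$ and $\check x$ solve (2) with $a=0$ and the same noise as $x$. Start $\tilde x$ from $x(t_N-\delta)$ and $\check x$ from $0$. By (10), $\check x(t_N)/\sqrt\delta$ is the Gaussian ensemble.

*Step 1: $\tilde x(t_N)$ satisfies (S).* The difference $u=\tilde x-\check x$ solves $\dot u_i=\sum_jc_{ij}(u_j-u_i)$ with symmetric coefficients $c_{ij}\ge0$. So $\sum|u_i|$ is nonincreasing, and $\mathbb E\sum|\tilde x_i(t_N)|=O(N)$.

Average (10) over the initial point. This gives $b=\frac{\beta N}{2\delta}(\hat\zeta-\tilde x)$, where $\hat\zeta$ is the conditional mean of $\zeta$ given the positions. Hence $\mathbb E\sum|\hat\zeta_i|=O(N)$. As the gradient of a symmetric convex function, $\hat\zeta$ is ordered in the same way as $\tilde x$. Telescoping gives
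$$\sum_{\varepsilon N\le i\le(1-\varepsilon)N}\mathbb E|b_{i+1}-b_i|\le\frac{CN}{\varepsilon\delta}=o(N^2).$$
Apply Lemma 2.1(a) and Theorem 1.1.

*Step 2: comparison of gaps.* We use the monotonicity of the gap dynamics, which was exploited by Tsai [28]. As a function of the gaps,
$$G_{i+1}-G_i=\frac2{g_i}-\sum_{j\ne i,i+1}\frac{g_i}{(x_j-x_i)(x_j-x_{i+1})}$$
is nondecreasing in $g_k$ for $k\ne i$. Its sum over $i$ is $G_N-G_1$, which is nonincreasing in every gap.

The differences $d_i=g_i-\tilde g_i$ are absolutely continuous. For almost every time they satisfy
$$\dot d_i=\sum_kM_{ik}d_k+a_{i+1}-a_i,$$
where $M_{ik}\ge0$ for $i\ne k$ and $\sum_iM_{ik}\le0$. These two properties imply
$$\sum_i1_{d_i>0}(Md)_i\le\sum_k(d_k)_+\sum_iM_{ik}\le0,$$
and similarly for negative parts. Therefore $\mathbb E\sum_i|g_i-\tilde g_i|\le2\delta V_N$ at time $t_N$.

The same argument applied to $\check x$ and $\tilde x$ gives $\tilde g_i\ge\check g_i$. So $\sqrt\delta/(N\tilde g_I)$ is tight, and
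$$g_I/\tilde g_I-1=O_P(\sqrt\delta\,V_N)=o_P(1).$$
Together with Step 1, this proves (S) for $x(t_N)$. Under the alternative hypothesis, choose $\delta$ with $N\delta\to\infty$ and $\delta V_N\to0$. Then $\tilde g_I/g_I-1=O_P(\delta V_N)$. ∎

*Proof of Theorem 1.3.* Let $e_0=\inf e$. For a regular density $\rho$, write the boundary value of its Stieltjes transform as $p+i\pi\rho$. The imaginary part of its cube has integral zero, which gives the classical identity
$$\int p^2\rho=\frac{\pi^2}3\int\rho^3 .$$

*Upper bound.* Let $\rho\in C_c^\infty$ be a probability density, and put
$$U(t)=\beta\int\log|t-s|\,\rho(s)\,ds+U_0(t).$$
Here $U_0\ge0$ is smooth, vanishes on the support of $\rho$ and is quadratic at infinity. The ensemble with $F_N\propto e^{-N\sum U(x_i)}$ has equilibrium density $\rho$. Its mean empirical measure converges to $\rho$ together with all moments, and $\mu_N\to\rho$ in probability [22]. Since $U'=-\beta p$ on the support, the square root of this ensemble has energy $N^3(e(\rho)+o(1))$. Such densities approximate the infimum of $e$. Hence $\mathcal H_N(\psi_N)\le N^3(e_0+o(1))$, which also gives (T).

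*Lower bound.* By approximation in the form norm, we may take $\phi$ smooth and compactly supported. Put $F_N=|\phi|^2$. The kinetic energy is at least $\frac14\mathbb E|b|^2$.

Let $\eta\to0$ with $N\eta\to\infty$, and use (7) with $\psi=p$. Then $\xi=\operatorname{Re}\mathsf s(\cdot+2i\eta)$, and
$$\sum_i|\xi'(x_i)|\le\frac{CN}\eta\int\rho_\eta^2,\qquad|\partial_{x_i}p|\le\frac1{N\eta^2},\qquad\int\xi^2d\mu_N\le\int p^2\rho_\eta.$$
The last bound is Jensen's inequality. Expanding the square and using $\int\rho_\eta^2\le1+\int\rho_\eta^3$, we find
$$\frac1{N^3}\mathbb E\sum_i(b_i-\beta N\xi(x_i))^2\le\frac{\mathbb E|b|^2}{N^3}-\Big(\frac{\beta^2\pi^2}3+o(1)\Big)\mathbb E\int\rho_\eta^3+o(1).\tag{11}$$
In particular, $\mathbb E\int\rho_\eta^3$ is bounded. Along subsequences, $\mu_N$ and $\rho_\eta$ converge in law to the same random measure. Lower semicontinuity gives
$$\liminf\mathbb E\Big[\frac{\beta^2\pi^2}{12}\int\rho_\eta^3+\mathcal W(\mu_N)\Big]\ge e_0.$$
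Comparing with the upper bound shows that this expectation tends to $e_0$ and that the left side of (11) tends to zero. The total variation of $\xi$ is $O(1/\eta)=o(N)$. So Lemma 2.1(a) applies, and (S) follows.

If the minimizer $\rho$ is unique, then $\mu_N\to\rho$ in probability and $\mathbb E\int\rho_\eta^3\to\int\rho^3$. Uniform convexity gives $\mathbb E\|\rho_\eta-\rho\|_3^3\to0$, and Scheffé's lemma gives (LL). ∎

*Proof of Theorem 1.4.* Convolution with a sufficiently narrow Gaussian changes the law by at most $1/N$ in total variation and does not increase $\mathcal R$. So we may assume that $f$ is smooth.

Let $\bar f$ be the average of $f$ over conjugations by the orthogonal, unitary or symplectic group. Conjugations are isometries, so $\mathcal R(\bar f)\le\mathcal R(f)$. By Weyl's integration formula, the spectrum has density (1) with $F_N(x)=c\bar f(\operatorname{diag}x)$.

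For $i<j$ there are $\beta$ orthonormal directions $\mathsf e$ supported on the entries $(i,j)$ and $(j,i)$. Adding $t\mathsf e$ to $\operatorname{diag}x$ moves $x_i$ by $t^2/(2(x_i-x_j))+O(t^4)$, and moves $x_j$ by the opposite amount. Hence
$$c\,\nabla^2\bar f(\mathsf e,\mathsf e)=\frac{\partial_iF_N-\partial_jF_N}{x_i-x_j}.\tag{12}$$
The trace norm dominates the sum of the absolute diagonal entries in any orthonormal basis. Therefore
$$\beta D_N\le\mathcal R(f).$$
Parts (a) and (b) follow from Lemma 2.1(b), Proposition 5.1 and Theorem 1.1.

For (c), take $f\propto\Delta(H)^2e^{-N\operatorname{Tr}H^2}$, where the discriminant $\Delta(H)^2$ is a polynomial in the entries. The spectrum is a Gaussian ensemble with parameter $\beta+2$, so its spacing statistics converge to those of $\mathsf Q_{\beta+2}$.

If $\mathsf Q_{\beta+2}=\mathsf Q_\beta$, then the two versions of (4) would give $\mathbb E\,\partial_v\Psi=0$ for all $v$ and $\Psi$. This is false for $\Psi=\arctan r_0$ and $v=\delta_1-\delta_0$. Since $y_d/d\to1$, both laws are determined by dilation-invariant observables. Thus (S) fails.

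It remains to bound $\mathcal I$ and $\mathcal R$. Here $b_i=2G_i-2Nx_i$. Put
$$Y=\sum_{i\ne j}(x_i-x_j)^{-2}=\sum_iG_i^2.$$
Integration by parts against the field $G$ gives $(\beta+1)\mathbb EY=N^2(N-1)$. Hence $\mathbb E|b|^2=O(N^3)$, which is the bound on $\mathcal I$.

The Hessian of the invariant function $f$ at a diagonal matrix is block diagonal. On diagonal directions it equals $f\,(b\otimes b-M)$, with $M\ge0$ and $\operatorname{Tr}M=2Y+2N^2$. This block contributes $O(1)$ to $\mathcal R$. The remaining eigenvalues are given by (12). By convexity, $\sum_i(x_{i+d}-x_i)^{-2}\le Y/d^2$. So Cauchy–Schwarz gives
$$\sum_{i<j}\frac{|b_i-b_j|}{x_j-x_i}\le2|b|\sqrt Y\,(1+\log N).$$
Therefore $\mathcal R(f)=O(\log N)$. ∎

*Proof of Corollary 1.5.* For $f=e^{-NU}$ we have
$$\|\nabla^2f\|_1\le f\,(N^2|\nabla U|^2+N\|\nabla^2U\|_1).$$
Integration by parts, with a cutoff at infinity, gives $N\mathbb E|\nabla U|^2=\mathbb E\operatorname{Tr}\nabla^2U$. This proves (d).

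For convex $U$, the same two relations give $\mathcal R\le2\mathcal I$. Applying this to the Gaussian convolutions of $f$, which are log-concave, proves (a).

For (b), let $n\le2N^2$ be the dimension and let $\|\cdot\|$ be the gauge of the body. Multiply $H$ by an independent variable with law $\mathrm{Gamma}(n+1)/n$. This preserves (T) and all gap ratios. The product has density proportional to $e^{-n\|H\|}$, which is log-concave and satisfies $\mathcal I\le4r_N^{-2}$. Apply (a).

For (c), we have $\nabla^2(f_1*f_2)=\int\nabla f_1(\cdot-H)\otimes\nabla f_2(H)\,dH$. Hence $\mathcal R(f_1*f_2)\le\sqrt{\mathcal I(f_1)\mathcal I(f_2)}$. ∎

## Appendix: Equilibrium configurations and a compactness lemma

**Lemma A.1.** *Let $z$ be an ordered configuration for which $G_i(z)$ is constant on a block $B$ of size $K$. Put $\gamma_i=z_{i+1}-z_i$. There are numbers $\delta_i\ge0$ with $\sum\delta_i=o(K)$, uniformly in $z$, such that whenever $M\ge1$ and $i,\dots,i+M+1\in B$,*
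$$\chi(\gamma_{i+1}/\gamma_i)\le\delta_i,\qquad\gamma_i^2\sum_{j>i+M}(z_j-z_i)^{-2}\le4\delta_i+\frac{2\gamma_i}{z_{i+M}-z_i}.$$
*The mirror image of the second inequality also holds.*

*Proof.* Relabel so that $B=\{1,\dots,K\}$. For $1\le i,j<K$ put
$$c_{ij}=\frac1{(z_i-z_j)(z_{i+1}-z_{j+1})},\qquad o_i=\sum_{l\notin B}\frac{\gamma_i^2}{(z_i-z_l)(z_{i+1}-z_l)},$$
$$\delta_i=o_i+\sum_{j\ne i}c_{ij}(\gamma_i-\gamma_j)^2,\qquad t_i=\frac{\gamma_i}{z_{i+1}-z_1},\qquad t_i'=\frac{\gamma_i}{z_K-z_i}.$$
In $G_{i+1}(z)-G_i(z)=0$, pair the term $j+1$ of the first sum with the term $j$ of the second. Multiplying by $\gamma_i$ and summing over $i$ gives
$$\sum_{i<j}c_{ij}(\gamma_i-\gamma_j)^2+\sum_io_i=\sum_i(t_i+t_i')\le2K.\tag{13}$$

Suppose that $n$ indices have $t_i\ge\varepsilon$. Choose $q$ with $(1-\varepsilon)^q\le\varepsilon/2$. If $j<i$ are two of these indices, at least $q$ apart in their list, then
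$$\gamma_j\le z_{j+1}-z_1\le(1-\varepsilon)^q(z_{i+1}-z_1)\le\gamma_i/2.$$
Such a pair contributes at least $\varepsilon^2/4$ to (13). Hence $n\le q+4\sqrt K/\varepsilon$, and so $\sum t_i=o(K)$. By symmetry $\sum t_i'=o(K)$. Now (13) gives $\sum\delta_i=o(K)$.

The term $j=i+1$ of $\delta_i$ is $\chi(\gamma_{i+1}/\gamma_i)$, which proves the first inequality.

For the second, particles outside $B$ contribute at most $o_i$. Let $i+M\le j<K$. If $\gamma_j\le\gamma_i/2$, then
$$\frac{\gamma_i^2}{(z_{j+1}-z_i)^2}\le4c_{ij}(\gamma_i-\gamma_j)^2.$$
Otherwise the left side is at most $2\gamma_i\int_{z_j}^{z_{j+1}}(t-z_i)^{-2}dt$. Summing over $j$ completes the proof. ∎

**Lemma A.2.** *Let $\rho_n$ be Poisson smoothings of empirical measures, converging weakly to a probability measure $\mu$. Let $S_n=p_n+i\pi\rho_n$ be the boundary values of their Stieltjes transforms. Suppose that the integrals (8), formed with parameters $\varepsilon_n\to0$, are bounded by $J$. Then $\mu$ has a density $\rho$, and $\rho_n\to\rho$ in $L^1$.*

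*Proof.* Write $\mathcal C[g](\zeta)=\int g(t)(t-\zeta)^{-1}dt$. We use the identity $S_n^2=2\mathcal C[p_n\rho_n]$ and Kolmogorov's inequality $|\{|\mathcal C[g]|>\lambda\}|\le C\|g\|_1/\lambda$ for the boundary values.

*Uniform integrability.* Let $c_n$ be the $\rho_n$-mean of $p_n$ on a fixed interval of mass at least $1/2$. By (8), the integrals $\int|p_n-c_n|\rho_n/(1+|E|)$ are bounded. Hence
$$S_n(i)^2-2c_nS_n(i)=2\mathcal C[(p_n-c_n)\rho_n](i)$$
is bounded. Since $\operatorname{Im}S_n(i)$ is bounded below, the $c_n$ are bounded. Thus
$$\sup_n\int\frac{|p_n|\rho_n}{1+|E|}\,dE<\infty.\tag{14}$$
By Kolmogorov's inequality, $\rho_n^2\le|S_n|^2$ is locally bounded in weak $L^1$. So $(\rho_n)$ is uniformly integrable, and $\mu$ has a density $\rho$.

*Compactness.* Partition the line into intervals $\mathsf I$ of length $\delta$, with centres $E_{\mathsf I}$. Let $T_{\mathsf I,n}$ be the mass of the measure $\rho_n(E)\,dE/(|E-E_{\mathsf I}|+\delta)$. Let $c_{\mathsf I,n}$ be the mean of $p_n$ under this measure. For large $n$, the bound on (8) gives
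$$\sum_{\mathsf I}T_{\mathsf I,n}\int_{\mathsf I}|p_n-c_{\mathsf I,n}|\rho_n\le J.$$
At every Lebesgue point $E$ with $\rho(E)>0$, we have $\int\rho(E')|E-E'|^{-1}dE'=\infty$. Given $\Lambda$, we can therefore choose $\delta$ and finitely many intervals with $\lim_nT_{\mathsf I,n}>\Lambda$ that carry all but $1/\Lambda$ of the mass of $\rho$.

By (14) and Montel's theorem, there is a subsequence along which the following hold for each chosen interval:

- $c_{\mathsf I,n}\to c_{\mathsf I}$;
- $\int_{\mathsf I}|p_n-c_{\mathsf I}|\rho_n\to m_{\mathsf I}$, where $\sum m_{\mathsf I}\le J/\Lambda$;
- $\mathcal C[1_{\mathsf I^c}(p_n-c_{\mathsf I})\rho_n]$ converges locally uniformly in the interior of $\mathsf I$.

Now $(S_n-c_{\mathsf I})^2-c_{\mathsf I}^2=2\mathcal C[(p_n-c_{\mathsf I})\rho_n]$. Since $S_n$ and $S_{n'}$ lie in the upper half-plane,
$$\pi^2|\rho_n-\rho_{n'}|^2\le|(S_n-c_{\mathsf I})^2-(S_{n'}-c_{\mathsf I})^2|.$$
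By Kolmogorov's inequality, the subset of the chosen intervals where $|\rho_n-\rho_{n'}|>\lambda$ has measure at most $CJ/(\Lambda\lambda^2)+o(1)$.

Let $\Lambda\to\infty$ along a diagonal subsequence. Uniform integrability and tightness show that this subsequence is Cauchy in $L^1$, and its limit must be $\rho$. The argument applies to every subsequence, which proves the lemma. ∎
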